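\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|_{\eps}}

\title{\textbf{\Large A Reflected Fourth-Order SPDE Driven by Multiplicative Space-Time White Noise}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

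\begin{abstract}
\noindent
We consider a stochastic PDE on the torus with leading operator $\Delta^2$, driven by multiplicative space-time white noise and reflected at zero. The equation describes a fluctuating membrane above a hard wall. It has no maximum principle, which is the basis of the theory for the reflected stochastic heat equation. We prove strong existence and pathwise uniqueness in dimensions one, two and three, for Lipschitz coefficients with a volatility that does not vanish at the wall. These are all the dimensions in which the linear equation has function-valued solutions. The solution is shown to have the H\"older exponents of the linear equation. Uniqueness is obtained from the geometry of the contact set: the noise forces this set to be porous at every time and to have parabolic dimension at most $2+d/2$.
\end{abstract}

\section{Introduction}

An interface which resists stretching relaxes according to a second-order equation. One which resists bending, such as a stiff polymer or a lipid membrane, relaxes according to a fourth-order equation. If the interface is also subject to noise and lies above an impenetrable wall, we are led to the problem
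\begin{equation}\label{spde}
\frac{\partial u}{\partial t}=-\Delta^2u+\Delta b(u)+f(u)+\sigma(u)\dot W+\eta,\qquad u\ge0,\qquad \int u\dd\eta=0 .
\end{equation}
Here $x\in\T=\R^d/\Z^d$, $\dot W$ is space-time white noise, and the non-negative measure $\eta$ is the force exerted by the wall. We take $d\in\{1,2,3\}$ and set
\[
\alpha:=2-\frac d2 .
\]
The linear equation has spatial H\"older regularity of every order below $\alpha$. For $d\ge4$ its solution is not a function.

\subsection{Reflected SPDEs and Fourth-Order Equations in the Literature}

The reflected stochastic heat equation on an interval was introduced by Nualart and Pardoux \cite{NP} for additive noise. For multiplicative noise, existence is due to Donati-Martin and Pardoux \cite{DMP} and uniqueness to Xu and Zhang \cite{XZ}. H\"older continuity was proved in \cite{DZh}, and the contact set was studied for additive noise in \cite{DMZ}. These works rely on the maximum principle. In particular, it makes the solution of the obstacle problem a Lipschitz function of the obstacle in the supremum norm, and the Picard iteration of \cite{XZ} is built on this estimate.

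Debussche and Zambotti \cite{DZ} pointed out that the second-order techniques break down for $\Delta^2$. They solved a one-dimensional conservative Cahn--Hilliard equation with reflection by using its gradient structure and explicit invariant measure; see also \cite{G,DG}. That method requires additive noise. The theory of monotone operators gives generalised solutions in a Hilbert space for continuous additive inputs, as in R\u{a}\c{s}canu \cite{R}. It allows state-dependent noise when the noise is of Hilbert--Schmidt type \cite{R,S}, which excludes \eqref{spde}. Without reflection, fourth-order equations with multiplicative white noise in $d\le3$ go back to Cardon-Weber \cite{CW}. The deterministic obstacle problem for $\partial_t+\Delta^2$ was studied by Novaga and Okabe \cite{NO}, for regular obstacles which do not depend on time.

We know of no earlier well-posedness result for a fourth-order equation with pointwise reflection and multiplicative white noise, even for $d=1$.

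\subsection{Main Results and Contributions}

Suppose that $b,f,\sigma$ are Lipschitz, that $\sigma(0)\ne0$, and that the initial condition is non-negative and of class $C^\alpha$. We prove that \eqref{spde} has a global, pathwise unique, strong solution (Theorem \ref{main}). For every $\gamma<\alpha$ it is of class $C^\gamma$ in space and $C^{\gamma/4}$ in time (Theorem \ref{holder}). These are the fourth-order counterparts of the theorems in \cite{NP,DMP,XZ,DZh}. The condition $\sigma(0)\neq0$ is not needed for weak existence or for regularity. We do not prove uniqueness when $\sigma(0)=0$, and we do not treat the mass-conserving reflection of \cite{DZ}.

Following \cite{NP,XZ}, we separate the equation into a linear SPDE and a deterministic obstacle problem. In place of the maximum principle we use difference quotients and compactness, which give H\"older bounds for the obstacle problem and control its growth at contact points. This yields no Lipschitz estimate, so uniqueness needs a different argument.

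The energy inequality for the difference of two solutions contains the term $\int w\dd(\eta_1-\eta_2)$, where $w$ is the difference of the stochastic convolutions. To absorb this term we would like $w$ to have two derivatives, and it falls short by $d/2$. However, only its values near the contact sets matter. The part of $w$ at scale $\eps$ has energy density of order $\eps^{-d}$, so we need the contact sets to have parabolic codimension greater than $d$. We prove a local version of the statement that the codimension is at least $2+d/2$, which exceeds $d$ exactly when $d<4$. We also prove that the contact sets have holes at all times and all small scales. The holes supply the time regularity which the energy inequality lacks.

Section 2 states the deterministic results. Section 3 studies the contact set of an arbitrary solution, and Section 4 proves well-posedness and regularity. The appendices contain the kernel estimates and the proofs for Section 2.

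\subsection{An Application: A Membrane Above a Wall}

A nearly flat membrane with height $u$, unit bending rigidity and tension $a\ge0$, in a potential $\Phi$, has energy
\[
\int_{\mathbb{T}^2}\Big(\frac12|\Delta u|^2+\frac a2|\nabla u|^2+\Phi(u)\Big)\dd x .
\]
Its Langevin dynamics above a wall is \eqref{spde} with $d=2$, $b(u)=au$, $f=-\Phi'$ and constant $\sigma$. If the noise intensity varies with the distance from the wall, the Gibbs measure is in general no longer invariant. For Lipschitz $\Phi'$ our results cover both cases. They produce a continuous random surface whose contacts with the wall have parabolic dimension at most $3$, in a space-time of parabolic dimension $6$.

\section{A Deterministic Fourth-Order Obstacle Problem}

We write $\cL=\partial_t+\Delta^2$, and identify objects on $\T$ with their periodic lifts. Points of space-time are denoted by $\zeta=(t,x)$, and distances are measured by $|\zeta|=\max(|t|^{1/4},|x|)$. With $B_r(x)$ the closed ball, we use the backward cylinders
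\[
Q_r(\zeta):=[t-r^4,t]\times B_r(x),\qquad Q_r:=Q_r(0).
\]
If $Q$ has radius $r$ and $\gamma\in(0,1)$, then $[w]_{\gamma,Q}$ is the H\"older seminorm for this distance and $\|w\|_{\gamma,Q}:=\sup_Q|w|+r^\gamma[w]_{\gamma,Q}$. For $\gamma\in(0,2)$, $\sC^\gamma_T$ is the Banach space of functions on $[0,T]\times\T$ which are uniformly $C^\gamma$ in space and uniformly $C^{\gamma/4}$ in time. In H\"older conditions, exponent $1$ means Lipschitz. An \emph{affine} function is an affine function of $x$ alone.

\subsection{The Obstacle Problem on the Torus}

\begin{defn}
Let $w\in C([0,T]\times\T)$ with $w(0,\cdot)\ge0$. A pair $(u,\eta)$ solves the obstacle problem with input $w$ if:
\begin{enumerate}[(i)]
\item $u\in C([0,T]\times\T)$, $u\ge0$ and $u(0,\cdot)=w(0,\cdot)$.
\item $\eta$ is a finite non-negative measure on $[0,T)\times\T$ and $\int u\dd\eta=0$.
\item On setting $u(t)=w(t)=w(0)$ for $t<0$, we have $\cL(u-w)=\eta$ in the sense of distributions on $(-\infty,T)\times\T$.
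\end{enumerate}
\end{defn}

This extension to negative times is always understood.

\begin{thm}\label{obs}
Let $0<\gamma<\min(1,\alpha)$. For each $w\in\sC^\gamma_T$ with $w(0,\cdot)\ge0$ the obstacle problem has exactly one solution, and
\[
\|u\|_{\sC^\gamma_T}\le C_\gamma\|w\|_{\sC^\gamma_T}.
\]
If such inputs $w_n$ are bounded in $\sC^\gamma_T$ and converge uniformly to $w$, then $u_n\to u$ uniformly.
\end{thm}

We record an energy identity. Let $h$ be continuous, vanish for $t\le0$, and satisfy $\cL h=\mu+\Delta F_1+F_0$, where $\mu$ is a finite signed measure and $F_0,F_1\in L^2$. By continuity of $h$, the measure $\mu$ charges no time slice. Moreover $h\in L^2_tH^2_x$ and
\begin{equation}\label{energy}
\frac12\|h(t)\|_2^2+\int_0^t\|\Delta h\|_2^2\dd s=\int_{[0,t]\times\T}h\dd\mu+\int_0^t\!\!\int_{\T}(F_1\Delta h+F_0h).
\end{equation}
To see this, mollify in space, apply the chain rule in time, and use the uniform convergence of the mollifications of $h$.

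\subsection{The Obstacle Problem on a Cylinder}

\begin{defn}
A pair $(u,\eta)$ is a local solution on a cylinder $Q$ with input $w\in C(Q)$ if $0\le u\in C(Q)$, $\eta$ is a finite non-negative measure on the interior of $Q$, $\int u\dd\eta=0$, and $\cL(u-w)=\eta$ in that interior.
\end{defn}

We call $p\in C(Q)$ \emph{caloric} if $\cL p=0$ in the interior of $Q$. The input can always be replaced by $w-p$ with $p$ caloric.

\begin{thm}\label{local}
There are constants $C$ and $\theta$, depending only on $d$, with $1/\theta\ge100$ an integer, such that every local solution on $Q=Q_r(\zeta)$ satisfies:
\begin{enumerate}[(i)]
\item $\eta(Q_{r/2}(\zeta))\le Cr^d\big(\sup_Qu+\sup_Q|w|\big)$.
\item If $u(\zeta)=0$, then $\sup_{Q_{\theta r}(\zeta)}u\le\frac12\theta^\alpha\sup_Qu+C\|w\|_{1/4,Q}$.
\end{enumerate}
\end{thm}

We fix this $\theta$ and put $r_j:=\theta^j$. The \emph{nodes} of generation $j$ are the points $(s,y)\in r_j^4\Z\times(r_j\Z^d/\Z^d)$. The \emph{cell} of such a node is $[s,s+r_j^4)\times(y+[0,r_j)^d)$.

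\section{The Reflected Equation and its Contact Set}

\subsection{Formulation of the Problem}

Let $(\Omega,\sF,\sF_t,\mathbb P)$ satisfy the usual conditions and carry an $\sF_t$-space-time white noise $W$ on $\T$. Stochastic integrals are those of Walsh \cite{W}, and $W(\psi)=\int\psi\dd W$. Our conditions are as follows.
\begin{enumerate}[(I)]
\item $b,f,\sigma:[0,\infty)\to\R$ are Lipschitz, with constant $L>0$.
\item $u_0\in C^\alpha(\T)$ is deterministic and non-negative.
\item $\sigma(0)\ne0$.
\end{enumerate}
Conditions (I) and (II) are in force throughout.

\begin{defn}
A solution of \eqref{spde} consists of a continuous adapted random field $u\ge0$ and an adapted non-negative random measure $\eta$ on $[0,\infty)\times\T$, finite on bounded time intervals, such that $\int u\dd\eta=0$ and, for $\varphi\in C^4(\T)$, almost surely for all $t\geq 0$,
\begin{equation}\label{weak}
\begin{split}
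\langle u(t),\varphi\rangle=\langle u_0,\varphi\rangle&+\int_0^t\big(-\langle u,\Delta^2\varphi\rangle+\langle b(u),\Delta\varphi\rangle+\langle f(u),\varphi\rangle\big)\dd s\\
&+\int_0^t\!\!\int_{\T}\sigma(u)\varphi\dd W+\int_{[0,t]\times\T}\varphi\dd\eta .
\end{split}
\end{equation}
It is strong if it is adapted to the augmented filtration of $W$.
\end{defn}

Let $K$ be the kernel of $e^{-t\Delta^2}$, set to zero for $t\le0$, and let $*$ denote space-time convolution. For a continuous adapted $u\geq 0$ define, with integrands set to zero at negative times,
\begin{equation}\label{input}
w[u]:=e^{-t\Delta^2}u_0+K*\big(\Delta b(u)+f(u)\big)+K*\big(\sigma(u)\dot W\big).
\end{equation}
By Proposition \ref{kernel} and localisation, $w[u]\in\sC^\gamma_T$ for all $\gamma<\alpha$. A solution of \eqref{spde} is precisely an adapted solution of the obstacle problem with input $w[u]$. In particular, it belongs to $\sC^{1/4}_T$.

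For the rest of this section we fix a solution and $T>0$. We write $w=w[u]$ and
\[
\Gamma_T:=\{(t,x)\in[0,T]\times\T: u(t,x)=0\}.
\]
The letter $X$ stands for an almost surely finite random constant, which may change between lines.

\subsection{Growth at Contact Points}

There are exceptional points at which the noise at scale $r$ is much larger than $r^\alpha$. We first show that no point is exceptional on average over scales. Put
\[
N_j(\zeta):=r_j^{-\alpha}\inf_{p\text{ caloric}}\|w-p\|_{1/4,Q_{r_j}(\zeta)} .
\]

\begin{lem}\label{noise}
Almost surely, $\sum_{j=1}^kN_j(\zeta)\le Xk$ for all $k\ge1$ and $\zeta\in[0,T]\times\T$.
\end{lem}

\begin{proof}
The quantity $N_j$ is subadditive in $w$. The first two terms of \eqref{input} belong to $\sC^\alpha_T$. Subtracting a constant, or an affine Taylor polynomial if $d=1$, shows that their contribution to $N_j$ is bounded. By localisation it remains to consider $w=K*(g\dot W)$, with $g$ predictable, $|g|\le1$, and $g=0$ at negative times. We set $\sF_s=\sF_0$ for $s<0$.

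Fix $\zeta=(t,x)$. For $i\ge0$ let $W_i$ be the convolution of the noise $g\dot W$ restricted to the times $(t-r_i^4,t-r_{i+1}^4]$, and let
\[
\Omega_i:=r_i^{-\alpha}\sup_{r_i\le R\le1}(r_i/R)^{3/8}\|W_i\|_{1/4,Q_R(\zeta)} .
\]
This variable is $\sF_{t-r_{i+1}^4}$-measurable. The field $W_i$ vanishes before time $t-r_i^4$. Cover $B_R(x)$ by $C(R/r_i)^d$ overlapping balls of radius $r_i$ and use Proposition \ref{kernel}(iii). Conditionally on $\sF_{t-r_i^4}$, the $L^p$-norm of $\|W_i\|_{1/4,Q_R(\zeta)}$ is then at most $C\sqrt p\,r_i^\alpha(R/r_i)^{1/4+d/p}$. Summing over dyadic values of $R/r_i$, the conditional $L^p$-norm of $\Omega_i$ is at most $C\sqrt p$ for all large $p$. With Jensen's inequality this gives
\begin{equation}\label{expmom}
\E\big[e^{a\Omega_i}\mid\sF_{t-r_i^4}\big]\le e^{Ca},\qquad 0\le a\le1 .
\end{equation}
The function $w-\sum_{i\ge j}W_i$ is caloric on $Q_{r_j}(\zeta)$. Since $\alpha-3/8\ge1/8$, we have $N_j(\zeta)\le\sum_{i\ge j}\theta^{(i-j)/8}\Omega_i$. Therefore
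\[
\sum_{j=0}^kN_j(\zeta)\le C\sum_{i\ge0}a_i\Omega_i,\qquad a_i:=\theta^{(i-k)^+/8}.
\]
Successive conditioning in \eqref{expmom} yields $\mathbb P(\sum_ia_i\Omega_i>Ak)\le e^{(C-A)k}$. For large $A$ these probabilities are summable over $k$ and over the nodes of generation $k$ with time in $[0,T+1]$. The Borel--Cantelli lemma gives the bound at those nodes.

For general $\zeta$, take a node $\zeta'$ of generation $k$ within spatial distance $2r_k$, whose time lies in $[t,t+r_k^4)$. For $1\le j\le k$ we have $Q_{r_j}(\zeta)\subset Q_{r_{j-1}}(\zeta')$, and so $N_j(\zeta)\le\theta^{-\alpha}N_{j-1}(\zeta')$.
\end{proof}

\begin{prop}\label{growth}
Let $S_j(\zeta):=r_j^{-\alpha}\sup_{Q_{r_j}(\zeta)}u$. Almost surely, for all $k\ge1$ and $R\in(0,1]$,
\begin{align}
\sum_{j=1}^kS_j(\zeta)&\le Xk, &&\zeta\in\Gamma_T,\label{avg}\\
\sup_{Q_R(\zeta)}u&\le XR^\alpha\log(2/R), &&\zeta\in\Gamma_T,\label{sup}\\
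\eta(Q_R(\zeta))&\le XR^{d+\alpha}\log(2/R), &&\zeta\in[0,T]\times\T.\label{mass}
\end{align}
\end{prop}

\begin{proof}
At a contact point, Theorem \ref{local}(ii) gives $S_{j+1}\le\frac12S_j+CN_j$. Summing and using Lemma \ref{noise} proves \eqref{avg}, which implies \eqref{sup}. For \eqref{mass} we may assume that $R$ is small and that $Q_R(\zeta)$ meets $\Gamma_T$. Let $\zeta'$ be a point of this intersection with the latest time. The intersection lies in $Q_{2R}(\zeta')$. Apply Theorem \ref{local}(i) on $Q_{r_j}(\zeta')$ with $4R\le r_j<4R/\theta$, and use $S_j(\zeta')+N_j(\zeta')\le Xj$.
\end{proof}

\subsection{Thinness of the Contact Set}

We write $\Sigma^\eps$ for the closed parabolic $\eps$-neighbourhood of a set $\Sigma$ in $\R\times\T$, and $|A|$ for the Lebesgue measure of a set $A$.

\begin{defn}
Let $\kappa\in(0,1)$ and $n\ge1$. A compact set $\Sigma\subset[0,\infty)\times\T$ is $(\kappa,n)$-thin if:
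\begin{enumerate}[(a)]
\item For all $r\le1/n$, $t\ge r^4$ and $x$, the cylinder $Q_r(t,x)$ contains a cylinder $Q_{r^{1+\kappa}}(t,y)$ which is disjoint from $\Sigma$.
\item For all $\eps,R\in(0,1]$ and all $\zeta$, we have $|\Sigma^\eps\cap Q_R(\zeta)|\le n\,\eps^{4-\alpha-\kappa}R^{d+\alpha}$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thin}
Assume (III) and let $\kappa\in(0,1)$. Almost surely, $\Gamma_T$ is $(\kappa,n)$-thin for some $n$. In particular, its parabolic upper box dimension is at most $d+\alpha=2+d/2$.
\end{thm}

Near the wall we can replace $\sigma(u)$ by $\sigma(0)$, in the following sense.

\begin{lem}\label{freeze}
Let $\Psi_j$ be deterministic families of at most $Cr_j^{-C}$ bounded, compactly supported functions on $[0,\infty)\times\T$. Almost surely, for all large $j$, every $\psi\in\Psi_j$ for which $u\le r_j^{1/8}$ on $\{\psi\ne0\}$ satisfies
\[
\Big|\int\sigma(u)\psi\dd W-\sigma(0)W(\psi)\Big|\le r_j^{1/16}\|\psi\|_2 .
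\]
\end{lem}

\begin{proof}
When $u\le r_j^{1/8}$ on $\{\psi\neq0\}$, the martingale $\int(\sigma(u)-\sigma(0))\psi\dd W$ has quadratic variation at most $L^2r_j^{1/4}\|\psi\|_2^2$. By the exponential martingale inequality, the assertion fails for a given $\psi$ with probability at most $2\exp(-r_j^{-1/8}/(2L^2))$. This is summable over $\psi$ and $j$.
\end{proof}

We use the bump function $\varphi(x):=\big((1-4|x|^2)^+\big)^8$. Just inside the boundary of its support, the leading term of $\Delta^2\varphi$ is a positive multiple of $(1-4|x|^2)^4$. Hence there is $\Lambda>0$ with
\begin{equation}\label{bump}
\Delta^2\varphi+\Lambda\varphi\ge0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thin}]
We may use Proposition \ref{growth} on any bounded time interval.

\emph{Step 1: holes.} Let $r=r_j$ and introduce the scales
\[
\ell:=r^{1+\kappa/10},\qquad\rho:=r^{1+\kappa/5},\qquad\delta:=r^{1+\kappa}.
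\]
For each $x'\in r_{j+1}\Z^d/\Z^d$ fix at least $cr/\ell$ disjoint balls $B_{\ell/2}(y_m)$ inside $B_{r/2}(x')$. For $t_1\in\delta^4\Z\cap[\rho^4,T+1]$ consider the functions
\[
\psi_m(s,y):=\one_{(t_1-\rho^4,t_1]}(s)\,\varphi\big((y-y_m)/\ell\big),\qquad\|\psi_m\|_2=c\rho^2\ell^{d/2}.
\]
For fixed $(t_1,x')$ the variables $W(\psi_m)$ are independent. Outside an event of probability $e^{-cr/\ell}$, one of them satisfies
\begin{equation}\label{up}
\sigma(0)W(\psi_m)\ge|\sigma(0)|\,\|\psi_m\|_2 .
\end{equation}
Almost surely, for large $j$, such an $m$ therefore exists for every $(t_1,x')$.

Suppose that $t\in[r^4,T+1]$ and that $Q_\delta(t,y)$ contains a zero $\zeta_y$ of $u$ for every $y\in B_r(x)$. Choose $t_1\in(t-2\delta^4,t-\delta^4]$ and $x'$ in the grids above, with $B_{r/2}(x')\subset B_r(x)$. Then $(t_1,y)\in Q_{2\delta}(\zeta_y)$ and $[t_1-\rho^4,t_1]\times\{y\}\subset Q_{2\rho}(\zeta_y)$. By \eqref{sup},
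\[
u(t_1,\cdot)\le Xj\delta^\alpha\ \text{ on }B_r(x),\qquad u\le Xj\rho^\alpha\ \text{ on }[t_1-\rho^4,t_1]\times B_r(x).
\]
Apply \eqref{weak} between the times $t_1-\rho^4$ and $t_1$. The initial term and the reflection term are non-negative, so
\[
\int\sigma(u)\psi_m\dd W\le X\big(j\ell^d\delta^\alpha+j\rho^{4+\alpha}\ell^{d-4}+\rho^4\ell^{d-2}\big).
\]
After division by $\|\psi_m\|_2$, the right-hand side is at most
\[
X\big(j(\delta/\rho)^\alpha(\ell/\rho)^{d/2}+j(\rho/\ell)^{2+\alpha}+\ell^{d/2}\big)\le Xjr^{\kappa/4}.
\]
For large $j$ this contradicts \eqref{up} and Lemma \ref{freeze}. Thus some $Q_\delta(t,y)$ with $y\in B_r(x)$ misses $\Gamma_T$. The same is trivially true for $t>T+1$. For a general small radius $r$, property (a) follows by applying this conclusion with $\kappa/2$ and with $r_j\in(\theta r/2,r/2]$.

\emph{Step 2: counting low nodes.} Fix an integer $M$ and let $r=r_j$. Call a node $(s,y)$ of generation $j$ \emph{low} if $0\le s\le T$ and $u(s,\cdot)\le Mr^\alpha$ on $B_{r/2}(y)$. This is an $\sF_s$-measurable event. We claim that almost surely, for all $j\geq 1$, $R\in[r_j,1]$ and $\zeta$,
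\begin{equation}\label{count}
\#\{\text{low nodes of generation $j$ in }Q_R(\zeta)\}\le Xj^2(R/r_j)^{d+\alpha},
\end{equation}
where $X$ may depend on $M$. To each node attach
\[
\psi(t,x):=\one_{(s,s+r^4]}(t)\,e^{-\Lambda(t-s)/r^4}\varphi\big((x-y)/r\big),\qquad\xi:=-\operatorname{sgn}(\sigma(0))\frac{W(\psi)}{\|\psi\|_2}.
\]
Here $\|\psi\|_2=c_0r^{d+\alpha}$, and the sets $\{\psi\ne0\}$ are disjoint within a generation. By \eqref{bump}, $\partial_t\psi-\Delta^2\psi\le0$ for $s<t<s+r^4$. Testing the equation with $\psi$ and using $u\ge0$, we find at a low node that
\[
\int\psi\dd\eta\ge-\int\sigma(u)\psi\dd W-Mr^{d+\alpha}-Xr^{d+2}.
\]
At such a node $u\le Mr^\alpha+Xr^{1/4}$ on $\{\psi\ne0\}$, so Lemma \ref{freeze} applies. Call a low node \emph{forced} if $\xi\ge(M+2)/(c_0|\sigma(0)|)$. Since $\alpha<2$, for large $j$ every forced node satisfies $\eta(\{\psi\ne0\})\ge r^{d+\alpha}$. By \eqref{mass}, a cell of generation $i\le j$ then contains at most $Xj(r_i/r_j)^{d+\alpha}$ forced nodes of generation $j$.

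Let $n_{\rm l}$ and $n_{\rm f}$ count the low and forced nodes in a given cell. The variables $\xi$ attached to the nodes at time $s$ are independent standard Gaussians, independent of $\sF_s$. Conditioning successively in time gives $\E\exp(c_1n_{\rm l}-n_{\rm f})=1$ for a suitable $c_1=c_1(M)>0$. Hence $\mathbb P(c_1n_{\rm l}>n_{\rm f}+j^2)\le e^{-j^2}$. This is summable over $j$ and over the cells of generations $i\le j$ which meet $[0,T]\times\T$. Covering $Q_R(\zeta)$ by boundedly many cells of comparable size proves \eqref{count}. Almost surely it holds for every integer $M$.

\emph{Step 3: volume.} It suffices to consider $r_{k+1}<\eps\le r_k$ with $k\geq 1$. Put $\bar\eps:=r_k^{1-\kappa}$. By \eqref{avg}, each $\zeta'\in\Gamma_T$ has an index $j\in[(1-\kappa)k,k]$ with $S_j(\zeta')\le X/\kappa$. Take an integer $M\ge\theta^{-\alpha}X/\kappa$, which does not depend on $k$ or $\zeta'$. The node of generation $j+1$ whose cell contains $\zeta'$ is then low. Thus $\Gamma_T^\eps$ is covered by the $2r_j$-neighbourhoods of the low nodes of generation $j+1$, as $j$ runs over this range. For $R\ge\bar\eps$, \eqref{count} gives
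\[
|\Gamma_T^\eps\cap Q_R(\zeta)|\le X\sum_{(1-\kappa)k\le j\le k}j^2(R/r_j)^{d+\alpha}r_j^{4+d}\le Xk^3\bar\eps^{\,4-\alpha}R^{d+\alpha}.
\]
For $R<\bar\eps$ the final bound follows from $|Q_R|=CR^{4+d}$. As $k^3\bar\eps^{\,4-\alpha}\le C\eps^{4-\alpha-4\kappa}$ and $\kappa$ is arbitrary, this proves (b).
\end{proof}

\section{Well-Posedness of the Reflected Equation}

\subsection{Existence and Uniqueness}

\begin{thm}\label{main}
Let $d\in\{1,2,3\}$ and assume (I)--(III). Then \eqref{spde} has a strong solution on $[0,\infty)$. Any two solutions on the same filtered probability space, with the same noise and initial condition, coincide almost surely.
\end{thm}

We begin with two deterministic estimates for equations with a measure carried by a thin set. In this subsection, $\|\cdot\|_p$ of a space-time function is its norm in $L^p(\R\times\T)$. Let $\Sigma$ be $(\kappa,n)$-thin. Let $h\in C(\R\times\T)$ vanish for $t\le0$ and satisfy
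\begin{equation}\label{heq}
\begin{gathered}
(\cL+1)h=\mu+\Delta F_1+F_0,\\
\sup_t\|h(t)\|_2^2+\int_\R\|h(t)\|_{H^2}^2\dd t+\|F_0\|_2^2+\|F_1\|_2^2\le H^2,
\end{gathered}
\end{equation}
where $\mu$ is a finite signed measure carried by $\Sigma$ and $H$ is a number. The estimates below do not involve the total variation of $\mu$.

For a cell $P$ of generation $j\ge1$ with node $(s,y)$, put $P^*:=Q_{5r_j}(s+2r_j^4,y)$. Within a generation, these enlargements have bounded overlap.

\begin{lem}\label{affine}
There is $C_0\geq 1$, depending only on $d$, such that for each $j\ge1$ one can assign affine functions $p_P$ to the cells of generation $j$ with
\[
\Big(\sum_P\|h-p_P\|^2_{L^2(P^*)}\Big)^{1/2}\le C_n\,r_j^{2-C_0\kappa}H .
\]
\end{lem}

\begin{proof}
Write $r=r_j$. If $r>1/n$, take $p_P=0$. Also take $p_P=0$ if $P^*$ meets $\{t<r^4\}$; these cells contribute at most $Cr^4\sup_t\|h(t)\|_2^2$ to the sum.

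Rescale any other $P^*$ parabolically to a cylinder $I\times B$ of radius $5$. Off the image of $\Sigma$, the rescaled function satisfies $\cL\tilde h=\Delta\tilde F_1+\tilde F_0$, where $\tilde F_1$ and $\tilde F_0$ are the rescalings of $r^2F_1$ and $r^4(F_0-h)$. With all spatial norms taken in $L^2(B)$, put
\[
e(t):=\|\nabla^2\tilde h(t)\|+\|\tilde F_1(t)\|+\|\tilde F_0(t)\|,\qquad\delta:=r^\kappa .
\]
Cover $I$ by at most $C\delta^{-4}$ subintervals $I_i$ of length $\delta^4$, with consecutive ones overlapping in at least half their length. By (a) there are balls $B_i\subset B$ of radius $\delta$ such that $I_i\times B_i$ misses the image of $\Sigma$.

Let $\varphi_i$ be a translate and dilate of $\varphi$ with support $B_i$. Let $q_i(t)$ be the orthogonal projection of $\tilde h(t)$ onto affine functions in $L^2(\varphi_i\dd x)$. This projection fixes affine functions and has norm at most $C\delta^{-C}$ on $L^2(B)$. The second-order Poincar\'e inequality, and the equation tested against $\varphi_i$ times an affine function, give respectively
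\[
\|\tilde h(t)-q_i(t)\|\le C\delta^{-C}e(t),\qquad\|q_i'(t)\|\le C\delta^{-C}e(t)\qquad\text{for a.e. }t\in I_i .
\]
Here $q_i$ is absolutely continuous on $I_i$. Each overlap $I_i\cap I_{i+1}$ contains a set of positive measure on which $e(t)\le C\delta^{-2}\|e\|_{L^2(I)}$. At one such time the first inequality compares $q_i$ with $q_{i+1}$. Chaining along the intervals, all the $q_i(t)$ with $t\in I_i$ lie within $C\delta^{-C}\|e\|_{L^2(I)}$ of a single affine function $p$. Hence $\|\tilde h-p\|_{L^2(I\times B)}\le C\delta^{-C_0}\|e\|_{L^2(I)}$. Scaling back and summing over $P$ finishes the proof.
\end{proof}

From now on $\kappa$ is fixed by
\begin{equation}\label{kappa}
(2C_0+1)\kappa=1/8 .
\end{equation}
For $\eps\in(0,1]$, let $\mathcal V_\eps$ be the set of measurable functions $V$ on $\R\times\T$ such that
\[
0\le V\le\eps^{-d},\qquad\int_{Q_R(\zeta)}V\le\eps^\alpha R^{d+\alpha}\quad\text{for all $\zeta$ and all $R\le1$}.
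\]
Define $\tn{F}:=\sup_{V\in\mathcal V_\eps}\int|F|V$. This norm is translation invariant, so
\begin{equation}\label{norm}
\tn{J*F}\le\|J\|_1\tn{F},\qquad\tn{F}\le\eps^{-d}\|F\|_1 .
\end{equation}
Since $4-d=2\alpha$, property (b) shows that $c_n\eps^{\kappa-d}\one_{\Sigma^{10\eps}}\in\mathcal V_\eps$. Therefore
\begin{equation}\label{restrict}
\int_{\Sigma^{10\eps}}|F|\le C_n\eps^{d-\kappa}\tn{F}.
\end{equation}
For smooth $\psi$ we write $\cD_\eps\psi:=\eps^4|\partial_t\psi|+\sum_{i=0}^4\eps^i|\nabla^i\psi|$.

\begin{prop}\label{trace}
Under \eqref{heq}, for $\eps=r_k$ with $k\ge1$ and for smooth $\psi$,
\begin{align}
\Big|\int\psi\dd\mu\Big|&\le C_n\eps^{-2-C_0\kappa}H\,\|\cD_\eps\psi\|_{L^2(\Sigma^{10\eps})},\label{pair}\\
\tn{h^2}&\le C_n\eps^\alpha H^2 .\label{tr}
\end{align}
\end{prop}

\begin{proof}
Take a smooth partition of unity $(\chi_P)$ subordinate to the interiors of the sets $P^*$ of generation $k$, with $\cD_\eps\chi_P\le C$. As $\mu=\cL(h-p_P)+h-\Delta F_1-F_0$, integration by parts gives
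\[
\Big|\int\chi_P\psi\dd\mu\Big|\le C\big(\eps^{-4}\|h-p_P\|+\eps^{-2}\|F_1\|+\|h-F_0\|\big)\|\cD_\eps\psi\|,
\]
with norms in $L^2(P^*)$. Only the sets $P^*$ meeting $\Sigma$ contribute, and they lie in $\Sigma^{10\eps}$. The Cauchy--Schwarz inequality and Lemma \ref{affine} give \eqref{pair}.

Let $V\in\mathcal V_\eps$. If $q$ is affine on each cell of generation $j$, then $\sup_Pq^2\le Cr_j^{-4-d}\int_Pq^2$, and so $\int q^2V\le C\eps^\alpha r_j^{\alpha-4}\|q\|_2^2$. Let $h_j$ equal $p_P$ on each cell $P$ of generation $j$. From
\[
h=h_1+\sum_{j=1}^{k-1}(h_{j+1}-h_j)+(h-h_k)
\]
and Lemma \ref{affine}, we obtain
\[
\Big(\int h^2V\Big)^{1/2}\le C_nH\Big(\eps^{\alpha/2}+\eps^{\alpha/2}\sum_{j\ge1}r_j^{\alpha/2-C_0\kappa}+\eps^{\alpha-C_0\kappa}\Big).
\]
This proves \eqref{tr}, because $C_0\kappa<\alpha/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove uniqueness in Steps 1--4 and existence in Step 5. Let $(u_1,\eta_1)$ and $(u_2,\eta_2)$ be solutions and fix $T$.

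\emph{Step 1: localisation and energy.} Let $\Sigma_t$ be the union of the two contact sets up to time $t$. A union of two $(\kappa/3,n)$-thin sets is $(\kappa,2n)$-thin: for (a), find a hole in the second set inside a hole in the first. By Theorem \ref{thin}, $\Sigma_T$ is almost surely $(\kappa,n)$-thin for some $n$. Define
\[
\tau:=T\wedge\inf\big\{t\ge0:\Sigma_t\text{ is not $(\kappa,n)$-thin, or }\|u_1(t)+u_2(t)\|_\infty\ge n\big\}.
\]
Thinness of $\Sigma_t$ is a Borel condition on the paths up to time $t$, and it passes to compact subsets. So $\tau$ is a stopping time, and $\mathbb P(\tau<T)\to0$ as $n\to\infty$. It suffices to prove that
\[
v:=(u_1-u_2)\one_{[0,\tau)}
\]
vanishes. In Steps 1--4 all constants are deterministic and depend only on $d$, $L$ and $n$.

Let $G(t,x):=e^{-t}K(t,x)$ and put
\[
g:=(\sigma(u_1)-\sigma(u_2))\one_{[0,\tau]},\qquad w:=G*(g\dot W),\qquad z:=v-w\one_{[0,\tau)} .
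\]
Then $|g|\le L|v|$ almost everywhere. For $t<\tau$, let $\mu^t:=(\eta_1-\eta_2)\one_{[0,t]}$. Let $z^t$ equal $z$ up to time $t$ and solve $(\cL+1)z^t=0$ afterwards. It satisfies the equation in \eqref{heq} with $\mu=\mu^t$, $\Sigma=\Sigma_t$ and $|F_0|+|F_1|\le C|v|$. Since
\[
(u_1-u_2)(\eta_1-\eta_2)=-u_1\eta_2-u_2\eta_1\le0,
\]
the identity \eqref{energy} shows that the bound in \eqref{heq} holds for every $z^t$, with
\begin{equation}\label{H}
H^2:=C\Big(\sup_{t<\tau}\Big|\int w\dd\mu^t\Big|+\|v\|_2^2\Big).
\end{equation}
We take $C\ge1$, and an empty supremum is zero. The number $H$ is almost surely finite.

\emph{Step 2: the difference is small on thin sets.} Fix $\eps=r_k$ and $\lambda:=\eps^{-1/64}$. Put $J:=G^2$. At each point, $w$ is the terminal value of a martingale with quadratic variation $J*g^2$. Applying Lemma \ref{ratio} with $p=448$ and integrating over space-time gives
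\[
w^2\le L^2\lambda\,J*v^2+Z_k,\qquad Z_k\ge0,\qquad\E\|Z_k\|_1\le C\eps^7\,\E\|v\|_2^2 .
\]
It follows that $v^2\le2z^2+2Z_k+2L^2\lambda\,J*v^2$. Iterating this inequality,
\[
v^2\le C\lambda^7\Big(\sum_{i=0}^6J^{*i}*(z^2+Z_k)+J^{*7}*v^2\Big).
\]
By Proposition \ref{G}(i), $J$ is integrable and $J^{*7}\le Ce^{-t}\one_{t>0}$. The definition of $\mathcal V_\eps$ with $R=1$ then gives $\tn{J^{*7}*v^2}\le C\eps^\alpha\|v\|_2^2$. Also $\tn{z^2}\le C\eps^\alpha H^2$, by \eqref{tr} and monotone convergence as $t\uparrow\tau$. With \eqref{norm}, we conclude that
\begin{equation}\label{vsmall}
\tn{v^2}\le C\lambda^7\big(\eps^\alpha H^2+\eps^{-d}\|Z_k\|_1\big).
\end{equation}

\emph{Step 3: the reflection term at one scale.} Let $\Theta$ be smooth, supported in $\{|\zeta|\le1\}$, even in $x$, and of integral one. Put
\[
\Theta_k(t,x):=r_k^{-4-d}\Theta(t/r_k^4,x/r_k),\qquad w_k:=(\Theta_{k+1}-\Theta_k)*w .
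\]
By the stochastic Fubini theorem and Proposition \ref{G}(ii), each scaled derivative appearing in $\cD_\eps w_k$ is the convolution of $g\dot W$ with a kernel of $L^2$-norm at most $C\eps^\alpha$. Another application of Lemma \ref{ratio} gives a deterministic $J_k\geq 0$ and a random $Z_k'\ge0$ with
\[
(\cD_\eps w_k)^2\le\lambda\,J_k*v^2+Z_k',\qquad\|J_k\|_1\le C\eps^{2\alpha},\qquad\E\|Z_k'\|_1\le C\eps^7\,\E\|v\|_2^2 .
\]
We combine this with \eqref{pair}, \eqref{restrict}, \eqref{norm} and \eqref{vsmall}. Using $d+2\alpha=4$, \eqref{kappa} and $\alpha\geq 1/2$, we get for all $t<\tau$
\begin{equation}\label{scale}
\begin{split}
\Big|\int w_k\dd\mu^t\Big|^2&\le CH^2\eps^{-4-2C_0\kappa}\big(\lambda\eps^{4-\kappa}\tn{v^2}+\|Z_k'\|_1\big)\\
&\le C\eps^{1/4}H^4+CH^2Y_k^2 ,
\end{split}
\end{equation}
where $Y_k^2:=\eps^{-5}\|Z_k+Z_k'\|_1$. Note that $\E Y_k^2\le Cr_k^2\,\E\|v\|_2^2$.

\emph{Step 4: summation.} For any $m\ge1$ we have $w=\Theta_m*w+\sum_{k\ge m}w_k$, locally uniformly. By \eqref{pair}, $|\int\Theta_m*w\dd\mu^t|\le HY'_m$, where
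\[
Y_m':=Cr_m^{-3}\|\cD_{r_m}(\Theta_m*w)\|_2 .
\]
Since $G\in L^2$, It\^o's isometry gives $\E (Y_m')^2\le C_m\E\|v\|_2^2$. Insert this and \eqref{scale} into \eqref{H} to obtain
\[
H^2\le Cr_m^{1/8}H^2+CH\Big(Y_m'+\sum_{k\ge m}Y_k\Big)+C\|v\|_2^2 ,
\]
with $C$ independent of $m$. Choose $m$ so that $Cr_m^{1/8}\le1/2$. As $H<\infty$, we can absorb the terms containing $H$ on the right. Minkowski's inequality then gives $\E H^2\le C\E\|v\|_2^2$.

Apply this with $T$ replaced by $t\in(0,T]$, which does not change $z$ before time $t$. By continuity of $z$ on $[0,\tau)$, we obtain $\E\|z(t)\|_2^2\le C\int_0^t\E\|v(s)\|_2^2\dd s$ for $t<T$. Together with It\^o's isometry for $w(t)$, this yields
\[
\E\|v(t)\|_2^2\le C\int_0^t\big(1+(t-s)^{-d/4}\big)\,\E\|v(s)\|_2^2\dd s .
\]
The left-hand side is bounded and $d<4$, so Gronwall's lemma for integrable kernels gives $v=0$. Thus $u_1=u_2$, and \eqref{weak} gives $\eta_1=\eta_2$.

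\emph{Step 5: existence.} For $n\ge1$, let $u_n$ solve the obstacle problem with input $w_n:=w[\bar u_n]$, where $\bar u_n(t):=u_n((t-1/n)^+)$. Theorem \ref{obs} defines $u_n$ successively on intervals of length $1/n$. It is adapted, since the solution up to time $t$ is a measurable function of the input up to time $t$. For $\gamma<\min(1,\alpha)$ and large $p$, Theorem \ref{obs} and Proposition \ref{kernel} give
\[
\E\|u_n\|^p_{\sC^\gamma_t}\le C\,\E\|w_n\|^p_{\sC^\gamma_t}\le C\Big(1+\int_0^t\E\|\bar u_n(s)\|_\infty^p\dd s\Big),\qquad t\le T .
\]
These moments are finite by induction over the intervals, and are bounded uniformly in $n$ by Gronwall's lemma. Hence $(u_n,w_n)$ is tight in $(\sC^{1/4}_T)^2$.

Take two subsequences, jointly with $W$ viewed as a sequence of Brownian motions. Pass to a further subsequence and a Skorokhod representation. In the limit, $W$ is a white noise for the augmented filtration generated by all the limiting processes. Along each of the two subsequences, $u_n$ and $\bar u_n$ converge uniformly to the same field $u$, almost surely and in $L^p$. The usual passage to the limit in stochastic integrals identifies the limit of $w_n$ as $w[u]$. By the last assertion of Theorem \ref{obs}, $u$ solves \eqref{spde}.

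By uniqueness, which only concerns the time interval in question, the two limits coincide. We now use the criterion of Gy\"ongy and Krylov \cite[Lemma 1.1]{GK}: random elements of a Polish space converge in probability if every pair of subsequences has a further subsequence whose joint law converges to a law on the diagonal. Thus $u_n$ converges in probability on the original space. The limit is a strong solution on $[0,T]$, and these solutions are consistent as $T$ varies.
\end{proof}

\begin{rem}
Step 5 uses (III) only through uniqueness. Under (I) and (II) alone, it gives a solution on some probability space.
\end{rem}

\subsection{H\"older Continuity}

\begin{thm}\label{holder}
Under (I) and (II), every solution of \eqref{spde} almost surely belongs to $\sC^\gamma_T$ for all $0<\gamma<\alpha$ and $T>0$.
\end{thm}

\begin{proof}
We have $u=w[u]+K*\eta$, and $w[u]$ has the stated regularity. A smooth partition of unity in time writes $K$ as a smooth kernel plus $\sum_RK_R$, where $R\le1$ is dyadic and $K_R$ is supported where $t$ is comparable to $R^4$. The rapid spatial decay of $K$ and \eqref{mass} give
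\[
|\partial_t^i\nabla^j(K_R*\eta)|\le XR^{\alpha-4i-j}\log(2/R)\qquad\text{on }[0,T]\times\T
\]
for $i\le1$ and $j\le2$. By interpolation $\|K_R*\eta\|_{\sC^\gamma_T}\le XR^{\alpha-\gamma}\log(2/R)$, which is summable.
\end{proof}

\appendix

\section{Kernel and Martingale Estimates}

The kernel $K$ is the periodisation of $K_0(t,x)=t^{-d/4}k(t^{-1/4}x)$, where $k$ is an even Schwartz function of integral one. It is bounded for $t\geq 1$, and for $0<t\le T$,
\begin{equation}\label{K}
\|\partial_t^i\nabla^jK(t)\|_{L^q(\T)}\le Ct^{-i-j/4-(d/4)(1-1/q)} .
\end{equation}

\begin{prop}\label{kernel}
Let $t\le T$, let $p$ be sufficiently large, and let $g$ be predictable.
\begin{enumerate}[(i)]
\item If $Y=e^{-t\Delta^2}u_0+K*(\Delta F_1+F_0)$, then
\[
\|Y\|^p_{\sC^\alpha_t}\le C\Big(\|u_0\|_{C^\alpha}^p+\int_0^t\big(\|F_0(s)\|_\infty+\|F_1(s)\|_\infty\big)^p\dd s\Big).
\]
\item For $\gamma<\min(1,\alpha)$, we have $\E\|K*(g\dot W)\|^p_{\sC^\gamma_t}\le C\int_0^t\E\|g(s)\|_\infty^p\dd s$. If $g$ is bounded, then $K*(g\dot W)\in\sC^\gamma_T$ almost surely for all $\gamma<\alpha$.
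\item Suppose that $|g|\le1$ and that $g$ vanishes outside the times $(t-r^4,t]$, where $r\le1$. Conditionally on $\sF_{t-r^4}$, the $L^p$-norm of $\|K*(g\dot W)\|_{1/4,Q_r(t,x)}$ is at most $C\sqrt p\,r^\alpha$, with $C$ independent of $p$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The semigroup is bounded on $C^\alpha$. Since $k$ is even, $\|(e^{-s\Delta^2}-1)F\|_\infty\le Cs^{\alpha/4}\|F\|_{C^\alpha}$. By \eqref{K}, $e^{-s\Delta^2}\Delta$ has norm at most $Cs^{-7/8}$ from $L^\infty$ to $C^\alpha$, and at most $Cs^{-1/2}$ on $L^\infty$. H\"older's inequality with $p>8$ gives the claim.

(ii) Let $0\le a<\min(1,\alpha)$ and $\zeta_i=(t_i,x_i)$. From \eqref{K},
\begin{equation}\label{inc}
\|K(t_1-s,x_1-\cdot)-K(t_2-s,x_2-\cdot)\|_2^2\le C|\zeta_1-\zeta_2|^{2a}\sum_{i=1}^2(t_i-s)^{-d/4-a/2}\one_{s<t_i}.
\end{equation}
Here $d/4+a/2<1$. The first claim follows from the Burkholder and H\"older inequalities and Kolmogorov's criterion. For $d=1$, \eqref{inc} holds for all $a<3/2$ when $x_1=x_2$, and the same argument applies to $\partial_xK$ with $a<1/2$. This gives the remaining exponents.

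(iii) The constant in Burkholder's inequality for continuous martingales is at most $C\sqrt p$. By \eqref{inc} with $a=3/8$, increments have conditional $L^p$-norm at most $C\sqrt p\,r^\alpha(|\zeta_1-\zeta_2|/r)^{3/8}$. The field vanishes at time $t-r^4$. Apply Kolmogorov's criterion on the rescaled cylinder; its constant is uniform for $(4+d)/p\le1/16$.
\end{proof}

\begin{prop}\label{G}
Let $G=e^{-t}K$ and $J=G^2$, and let $\Theta_k$ be as in the proof of Theorem \ref{main}.
\begin{enumerate}[(i)]
\item $J\in L^1(\R\times\T)$ and $J^{*7}(t,x)\le Ce^{-t}\one_{t>0}$.
\item $\|\cD_{r_k}\big((\Theta_{k+1}-\Theta_k)*G\big)\|_2\le Cr_k^\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We have $\|J(t)\|_1\le Ce^{-2t}(1+t^{-d/4})$ and $\|J(t)\|_\infty\le Ce^{-2t}(1+t^{-d/2})$. In the sevenfold convolution, one time increment is at least $t/7$. Using the supremum norm for that factor gives
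\[
J^{*7}(t,x)\le Ce^{-2t}(1+t^{-d/2})(t+t^{1-d/4})^6 ,
\]
and $6(1-d/4)\ge d/2$ for $d\le3$.

(ii) For a frequency $(\omega,\xi)\in\R\times2\pi\Z^d$ put $N=1+|\omega|^{1/4}+|\xi|$. Then $|\hat G|\le CN^{-4}$. The function $\Theta_{k+1}-\Theta_k$ has integral zero and is even in $x$. Its Fourier transform, and those of its scaled derivatives, are therefore bounded by $C\min(1,r_kN)^2$. By Plancherel's theorem, the square of the norm is at most
\[
C\sum_{N\ge1\text{ dyadic}}N^{4+d}N^{-8}\min(1,r_kN)^4\le Cr_k^{2\alpha},
\]
since $0<2\alpha=4-d<4$.
\end{proof}

The next lemma is a consequence of the classical ratio inequalities for martingales; see \cite{FGSS}. We include a proof.

\begin{lem}\label{ratio}
Let $M$ be a continuous martingale with $M_0=0$ and $\E\langle M\rangle_\infty<\infty$. For $\lambda,p\ge1$,
\[
\E\big(M_\infty^2-\lambda\langle M\rangle_\infty\big)^+\le C_p\lambda^{-p}\,\E\langle M\rangle_\infty .
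\]
\end{lem}

\begin{proof}
For $\delta>0$ put $A=\delta+\langle M\rangle$, $a=p/(2p+2)$ and $N=\int A^{-a}\dd M$. Integration by parts in $M=\int A^a\dd N$ gives $|M_\infty|\le2A_\infty^a\sup|N|$. Also $\langle N\rangle_\infty\le(p+1)A_\infty^{1/(p+1)}$. By Burkholder's inequality,
\[
\E(M_\infty^2-\lambda A_\infty)^+\le\lambda^{-p}\,\E\frac{|M_\infty|^{2p+2}}{A_\infty^p}\le C_p\lambda^{-p}\,\E\sup|N|^{2p+2}\le C_p\lambda^{-p}\,\E A_\infty .
\]
Now let $\delta\downarrow0$.
\end{proof}

\section{Proofs of Theorems \ref{obs} and \ref{local}}

The class of local solutions is preserved by translation, parabolic scaling and multiplication by positive constants. For a cylinder $Q=I\times B$ put
\[
\cE_Q(h):=\sup_{t\in I}\|h(t)\|^2_{L^2(B)}+\int_I\|h(t)\|^2_{H^2(B)}\dd t .
\]
We start with a Caccioppoli inequality which has only an $L^1$-norm on the right.

\begin{lem}\label{cacc}
Let $h\in C(Q)$ satisfy $\cL h=\mu$ in the interior of $Q$, with $\mu$ a finite signed measure. Let $\chi:Q\to[0,1]$ be smooth and vanish near the bottom and the lateral boundary. Then
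\[
\cE_Q(\chi^6h)\le C_{\chi,Q}\Big(\|h\|^2_{L^1(Q)}+\int\chi^{12}\dd(h\mu)^+\Big).
\]
\end{lem}

\begin{proof}
Suppose first that $h$ is smooth, and set $F=\chi^6h$. Leibniz's rule gives
\[
\Delta h\,\Delta(\chi^{12}h)=(\Delta F+A_1)(\Delta F+A_2),\qquad|A_i|\le C(\chi^5|\nabla h|+\chi^4|h|),
\]
where $\Delta F+A_1=\chi^6\Delta h$. At each time, integration by parts gives
\[
\|\chi^5\nabla h\|_2^2\le\|\chi^4h\|_2\|\chi^6\Delta h\|_2+C\|\chi^4h\|_2^2 .
\]
Hence $\|A_i\|_2\le\delta\|\Delta F\|_2+C_\delta\|\chi^4h\|_2$ for every $\delta>0$. Testing the equation with $\chi^{12}h$, we obtain
\begin{equation}\label{c1}
\cE_Q(F)\le C\int_Q\chi^8h^2+C\sup_t\int_{Q\cap\{s\le t\}}\chi^{12}h\dd\mu .
\end{equation}
As $H^2\subset L^\infty$ for $d\le3$, we have $\int_QF^4\le C\cE_Q(F)^2$. Therefore
\[
\int_Q\chi^8h^2=\int_Q|F|^{4/3}|h|^{2/3}\le C\cE_Q(F)^{2/3}\|h\|_{L^1(Q)}^{2/3},
\]
and Young's inequality replaces the first term on the right of \eqref{c1} by $C\|h\|_{L^1(Q)}^2$.

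In general, apply this to mollifications of $h$ by non-negative kernels which average over earlier times, on a slightly smaller cylinder containing the support of $\chi$. They converge uniformly. The last term of \eqref{c1} is then at most $C\int\chi^{12}\dd(h\mu)^++o(1)$, and we conclude by lower semicontinuity.
\end{proof}

The next lemma shows that the problem with a vanishing input is strictly more regular than the noise. Its use of difference quotients is in the spirit of Frehse's work \cite{F} on the elliptic biharmonic obstacle problem. Put $\beta:=\alpha+1/4\in\{3/4,5/4,7/4\}$.

\begin{lem}\label{compact}
Consider local solutions on $Q_1$ with $\omega:=\sup|w|\le1$ and $|Q_1|^{-1}\int_{Q_1}|u-c|\le1$ for some constant $c\ge0$.
\begin{enumerate}[(i)]
\item We have $\eta(Q_{0.9})\le C$.
\item For a sequence of such solutions with $\omega_n\to0$, a subsequence of $u_n-c_n$ converges in $L^1(Q_{1/2})$. The limit $U$ is $C^\beta$ in space and $C^{\beta/4}$ in time, with norms bounded by a constant depending only on $d$.
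\end{enumerate}
\end{lem}

\begin{proof}
Let $z=u-c-w$, so that $\cL z=\eta$ and $z\eta\le\omega\eta$. Take $\chi$ as in Lemma \ref{cacc}, equal to one on $Q_{0.9}$, and put $A=\int\chi^{12}\dd\eta$. The lemma gives $\cE_{Q_1}(\chi^6z)\le C(1+A)$. Testing the equation with $\chi^{12}$ gives $A\le C(1+\cE_{Q_1}(\chi^6z)^{1/2})$. Both quantities are therefore bounded, which proves (i).

On $Q_{0.9}$ write $z=K_0*(\eta\one_{Q_{0.9}})+p$. Then $\cL p=0$ and $p$ is bounded in $L^1$, so its derivatives are bounded on $Q_{0.85}$ by the interior estimates for $\cL$. For small $e\in\R^d$ and $s>0$ put
\[
\delta_ez(t,x)=z(t,x)-z(t,x-e),\qquad\delta_sz(t,x)=z(t,x)-z(t-s,x).
\]
The bounds $\|\nabla K_0(t)\|_1\le Ct^{-1/4}$ and $\|\partial_tK_0(t)\|_1\le Ct^{-1}$ give
\begin{equation}\label{moduli}
\|\delta_ez\|_{L^1(Q_{0.8})}\le C|e|,\qquad\|\delta_sz\|_{L^1(Q_{0.8})}\le Cs\log(1/s)\le Cs^{3/4}.
\end{equation}
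If $(u',\eta',z')$ is a translate of $(u,\eta,z)$, then $(u-u')(\eta-\eta')\le0$. Hence $(z-z')(\eta-\eta')\le2\omega(\eta+\eta')$. Lemma \ref{cacc} now improves \eqref{moduli} to
\begin{equation}\label{diff}
\cE_{Q_{0.7}}(\delta_ez)\le C(|e|^2+\omega),\qquad\cE_{Q_{0.7}}(\delta_sz)\le C(s^{3/2}+\omega).
\end{equation}

Let $\omega_n\to0$. By \eqref{moduli} and the energy bound, a subsequence of $z_n$ converges in $L^1(Q_{0.7})$ to some $U$. Passing to the limit in \eqref{diff}, we find on $Q_{0.6}$ that
\[
\|U\|_{L^2_tH^3_x}\le C,\qquad\|\delta_sU\|_{L^\infty_tL^2_x}+\|\delta_sU\|_{L^2_tH^2_x}\le Cs^{3/4}.
\]
For $t\in[-2^{-4},0]$ let $U_s(t)$ be the average of $U$ over the times $[t-s,t]$. Then $U_s-U_{2s}$ is half the corresponding average of $\delta_sU$. Thus, on $B_{1/2}$,
\[
\|U_s(t)\|_{H^3}\le Cs^{-1/2},\qquad\|U_s(t)-U_{2s}(t)\|_{H^2}\le Cs^{1/4}.
\]
Interpolation gives $\|U_s(t)-U_{2s}(t)\|_{H^{9/4}}\le Cs^{1/16}$. Summing over dyadic $s$, we see that $U$ is bounded and continuous in time with values in $H^{9/4}\subset C^\beta$. Finally, $\beta+d/2=9/4$, so interpolation between $L^2$ and $C^\beta$ gives
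\[
\|\delta_sU(t)\|_\infty\le C\|\delta_sU(t)\|_2^{4\beta/9}\le Cs^{\beta/3}\le Cs^{\beta/4}.\qedhere
\]
\end{proof}

\begin{prop}\label{camp}
Let $0<\gamma<\min(1,\alpha)$. Every local solution on $Q_1$ satisfies
\[
\|u\|_{\gamma,Q_{1/2}}\le C_\gamma\big(\|u\|_{L^1(Q_1)}+\|w\|_{\gamma,Q_1}\big).
\]
\end{prop}

\begin{proof}
Let $O(\zeta,r)$ be the infimum over constants $c$ of the average of $|u-c|$ on $Q_r(\zeta)$. It is attained at some $c\ge0$. The limits $U$ in Lemma \ref{compact} have oscillation at most $C\vartheta^{\min(1,\beta)}$ on $Q_\vartheta$. Fix $\vartheta<1/2$ so that this is less than $\frac12\vartheta^\gamma$. We claim that
\begin{equation}\label{decay}
O(0,\vartheta)\le\tfrac12\vartheta^\gamma O(0,1)+C\sup_{Q_1}|w| .
\end{equation}
Otherwise there are counterexamples with $C=n$, which we normalise so that $O(0,1)=1$. Since $O(0,\vartheta)\le\vartheta^{-4-d}$, their inputs tend to zero uniformly. Lemma \ref{compact} then contradicts the choice of $\vartheta$.

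Apply \eqref{decay} at all centres and scales, subtracting a constant from $w$ each time. Iteration gives $O(\zeta,r)\le Cr^\gamma(\|u\|_{L^1(Q_1)}+[w]_{\gamma,Q_1})$ for $\zeta\in Q_{1/2}$ and $r\le1/2$. We finish with Campanato's argument. Summing over dyadic radii bounds the distance from $u(\zeta)$ to its average on $Q_r(\zeta)$ by the same quantity. If $\zeta'$ is no later than $\zeta$ and $|\zeta-\zeta'|\le r$, then $Q_r(\zeta')\subset Q_{2r}(\zeta)$, which compares the averages at the two points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By scaling we may take $Q=Q_1$; the mass of $\eta$ scales by $r^d$. Part (i) is Lemma \ref{compact}(i) with $c=0$, after normalisation.

For (ii), let $U$ be a limit as in Lemma \ref{compact} with $U\ge0$ and $U(0)=0$. If $\beta>1$, then $\nabla U(0)=0$. In every case $\sup_{Q_\theta}U\le C\theta^\beta$. Choose $\theta$, with $1/\theta\ge100$ an integer, so that $C\theta^\beta<\frac12\theta^\alpha$. If (ii) fails for every constant, there are local solutions with
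\[
u_n(0)=0,\qquad\sup_{Q_1}u_n=1,\qquad\|w_n\|_{1/4,Q_1}\le1/n,\qquad\sup_{Q_\theta}u_n\ge\tfrac12\theta^\alpha .
\]
By Lemma \ref{compact} with $c_n=0$ and Proposition \ref{camp}, a subsequence converges uniformly on $Q_{1/2}$ to such a $U$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obs}]
Uniqueness follows from \eqref{energy} for the difference of two solutions, because $(u_1-u_2)(\eta_1-\eta_2)\le0$.

For any solution, $z=u-w$ satisfies $\eta([0,t)\times\T)=\int_{\T}z(t)\le\|z(t)\|_2$. Since $z\eta=-w\eta$, \eqref{energy} gives $\|z(t)\|_2^2\le2\|w\|_\infty\,\eta([0,t)\times\T)$. Thus
\begin{equation}\label{apriori}
\eta([0,t)\times\T)\le\|z(t)\|_2\le2\|w\|_\infty .
\end{equation}
Applying Proposition \ref{camp} on the cylinders $Q_1(\zeta)$, with $\zeta\in[0,T]\times\T$, proves the H\"older bound.

Suppose that $w_n\to w$ as in the statement, and that each $w_n$ has a solution. By the H\"older bound and \eqref{apriori}, every subsequence has a further subsequence along which $u_n$ converges uniformly and $\eta_n$ converges weakly. The limit, with the measure restricted to $t<T$, solves the problem with input $w$. By uniqueness, the whole sequence $u_n$ converges. Mollifying $w$ with a non-negative kernel which averages over earlier times, we see that it only remains to prove existence for smooth inputs.

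On $L^2(\T)$ let $\Phi(u)=\frac12\|\Delta u\|_2^2$ if $0\le u\in H^2$, and $\Phi(u)=\infty$ otherwise. This functional is convex and lower semicontinuous. We use \cite[Theorem 3.6]{B}: if $F\in L^2(0,T;L^2)$ and $\Phi(u(0))<\infty$, then $u'+\partial\Phi(u)\ni F$ has a solution with $u'\in L^2(0,T;L^2)$ and $\Phi(u(t))$ bounded. Take $F=\cL w$ and $u(0)=w(0)$. The solution is continuous in $L^2$ and bounded in $H^2$, so it is jointly continuous because $d\le3$. For almost every $t$, the distribution $\eta(t):=u'+\Delta^2u-F$ satisfies $\langle\eta(t),q-u(t)\rangle\ge0$ whenever $0\le q\in H^2$. It is therefore a non-negative measure with $\langle\eta(t),u(t)\rangle=0$. Its mass $\int_{\T}(u'-F)$ is integrable in time, so $(u,\eta)$ solves the obstacle problem.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B} H. Brezis. \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}. North-Holland, 1973.
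\bibitem{CW} C. Cardon-Weber. Cahn--Hilliard stochastic equation: existence of the solution and of its density. \emph{Bernoulli} 7 (2001).
\bibitem{DMZ} R. C. Dalang, C. Mueller and L. Zambotti. Hitting properties of parabolic s.p.d.e.'s with reflection. \emph{Ann. Probab.} 34 (2006).
\bibitem{DZh} R. C. Dalang and T. Zhang. H\"older continuity of solutions of SPDEs with reflection. \emph{Commun. Math. Stat.} 1 (2013).
\bibitem{DG} A. Debussche and L. Gouden\`ege. Stochastic Cahn--Hilliard equation with double singular nonlinearities and two reflections. \emph{SIAM J. Math. Anal.} 43 (2011).
\bibitem{DZ} A. Debussche and L. Zambotti. Conservative stochastic Cahn--Hilliard equation with reflection. \emph{Ann. Probab.} 35 (2007).
\bibitem{DMP} C. Donati-Martin and E. Pardoux. White noise driven SPDEs with reflection. \emph{Probab. Theory Related Fields} 95 (1993).
\bibitem{FGSS} R. Fefferman, R. Gundy, M. Silverstein and E. M. Stein. Inequalities for ratios of functionals of harmonic functions. \emph{Proc. Natl. Acad. Sci. USA} 79 (1982).
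\bibitem{F} J. Frehse. Zum Differenzierbarkeitsproblem bei Variationsungleichungen h\"oherer Ordnung. \emph{Abh. Math. Sem. Univ. Hamburg} 36 (1971).
\bibitem{G} L. Gouden\`ege. Stochastic Cahn--Hilliard equation with singular nonlinearity and reflection. \emph{Stochastic Process. Appl.} 119 (2009).
\bibitem{GK} I. Gy\"ongy and N. Krylov. Existence of strong solutions for It\^o's stochastic equations via approximations. \emph{Probab. Theory Related Fields} 105 (1996).
\bibitem{NO} M. Novaga and S. Okabe. Regularity of the obstacle problem for the parabolic biharmonic equation. \emph{Math. Ann.} 363 (2015).
\bibitem{NP} D. Nualart and E. Pardoux. White noise driven quasilinear SPDEs with reflection. \emph{Probab. Theory Related Fields} 93 (1992).
\bibitem{R} A. R\u{a}\c{s}canu. Deterministic and stochastic differential equations in Hilbert spaces involving multivalued maximal monotone operators. \emph{Panamer. Math. J.} 6 (1996).
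\bibitem{S} L. Scarpa. On the stochastic Cahn--Hilliard equation with a singular double-well potential. \emph{Nonlinear Anal.} 171 (2018).
\bibitem{W} J. B. Walsh. An introduction to stochastic partial differential equations. In \emph{Lecture Notes in Math.} 1180, Springer, 1986.
\bibitem{XZ} T. Xu and T. Zhang. White noise driven SPDEs with reflection: existence, uniqueness and large deviation principles. \emph{Stochastic Process. Appl.} 119 (2009).
\end{thebibliography}

\end{document}
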